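\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\inv}{^{-1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}

\title{Hankel transforms for Langlands--Shahidi $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
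Let $M$ be a maximal Levi subgroup of a split $p$-adic group. We give an explicit formula for the Hankel transform that realizes the Langlands--Shahidi $\gamma$-factor on the Kloosterman integrals of $M$. It covers the Rankin--Selberg, exterior square and symmetric square $L$-functions in every rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb{Q}_p$, $M$ a split connected reductive group over $F$, and $r$ a representation of its dual group. Braverman and Kazhdan (\cite{BrK00}) proposed that the factors $\gamma(s,\pi,r,\psi)$ come from a Fourier transform on $M$. Such transforms can be constructed spectrally (\cite{G+25}). To use one in a trace formula, however, one needs to know its effect on orbital integrals. The operator that it induces on them is called the Hankel transform (\cite{Ngo20, Sak22a}).

For the Kuznetsov formula the orbital integrals are Kloosterman integrals, which are functions on a maximal torus $T$. Given a cocharacter $\mu$ of $T$, put
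$$
\cF_\mu\phi(t)=\int_{F^\times}\phi(t\mu(b))\psi(b)\,d^\times b .
$$
If $M=T$, the Hankel transform is the product of the $\cF_\mu$ over the weights of $r$. For the standard representation of $\GL_n$, Jacquet (\cite{Jac03}) found a formula which, in our normalization, reads
\begin{equation}\label{Jacquet}
\cF_{e_1}\circ\psi(t_2/t_1)\circ\cF_{e_2}\circ\cdots\circ\psi(t_n/t_{n-1})\circ\cF_{e_n}.
\end{equation}
Sakellaridis (\cite{Sak22b}) treated the symmetric square of $\GL_2$, where more complicated correction factors appear between the $\cF_\mu$. He posed the following problem and, together with its analogue for transfer operators, ranked it as the most important one left open by his work (\cite[\S1.6, (4)]{Sak22a}).

\begin{prob}\label{problem}
Generalize these Hankel transforms to higher rank, and explain the correction factors by which they differ from $\prod_\mu\cF_\mu$.
\end{prob}

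As far as we know, no other irreducible $r$ has been treated on the Kuznetsov formula. The case $n=2$ of \eqref{Jacquet} is applied globally in \cite{Li24}, and Hankel transforms of stable orbital integrals on $\mathrm{SL}_2$ and $\GL_2$ are computed in \cite{LN24}.

We solve Problem \ref{problem} for all pairs $(M,r)$ arising from the Langlands--Shahidi method for split groups. Thus $P=MN$ is a maximal parabolic subgroup of a split group $G$, and $r=\bigoplus_i r_i$ is the adjoint action on the Lie algebra dual to $N$. Let $\alpha_j$, $j\in J$, be the simple roots of $M$. Write $w=w_0w_J=s_{i_d}\cdots s_{i_1}$ as a reduced word, where $w_0$ and $w_J$ are the long Weyl elements of $G$ and $M$. This word orders the set $\cR$ of weights of $r$ as $\mu_1,\dots,\mu_d$. For $b\in(F^\times)^d$, the element
$$
\dot w\inv x_{i_d}(b_d)\cdots x_{i_1}(b_1)
$$
lies in the open cell $UT\bar U$. Let $\varepsilon_j(b)$ be the $j$-th simple root coordinate of its $\bar U$-component. This is a Laurent polynomial with integer coefficients (Lemma \ref{chart}).

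We write $\cO_f$ for the Kloosterman integral of $f$, $j_\pi$ for the Bessel function of $\pi$, and $\cC(M)$ for the Harish-Chandra Schwartz space. A positive character $\sigma$ of $M$ and a constant $s_0>0$ are defined in \S\ref{groups}, and $\pi_s=\pi\otimes\sigma^s$. Given $f,f'\in\sigma^s\cC(M)$, we call $f'$ an \emph{$r$-Fourier transform} of $f$ if
\begin{equation}\label{FE}
\int_M f'(g)\pi_s(g\inv)\,dg=\gamma(\pi_s)\int_M f(g)\pi_s(g\inv)\,dg,\qquad
\gamma(\pi_s)=\prod_i\gamma(1-is,\tilde\pi,r_i,\psi),
\end{equation}
for every irreducible tempered $\psi$-generic $\pi$. This is the analogue of the Godement--Jacquet functional equation, with the $\gamma$-factors of \cite{Sha90}.

\begin{thm}[The Hankel transform]\label{main}
Let $0<s<s_0$. Every $f\in\sigma^s\cC(M)$ has an $r$-Fourier transform. For any such transform $f'$ we have $\cO_{f'}=\cH\cO_f$, where
\begin{equation}\label{H}
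\cH\phi(t)=\int_{(F^\times)^d}\phi\big(t\mu_1(b_1)\cdots\mu_d(b_d)\big)\,
\psi\Big(\sum_{k=1}^d b_k+\sum_{j\in J}\frac{\varepsilon_j(b)}{\alpha_j(t)}\Big)\,d^\times b .
\end{equation}
The integral is the limit as $R\to\infty$, in the sense of distributions on $T$, of the integrals over $R\inv\le|b_k|\le R$. Moreover, $\cH j_{\pi_s}=\gamma(\pi_s)j_{\pi_s}$ for every irreducible tempered $\psi$-generic $\pi$.
\end{thm}

There is no condition on $p$ or on the ramification of $\pi$. The space $\sigma^s\cC(M)$ contains $C_c^\infty(M)$ and the basic function, so we also obtain the fundamental lemma for the Hecke algebra (Corollary \ref{FL}). Deleting the second sum in \eqref{H} leaves $\prod_\mu\cF_\mu$. Hence the whole correction is carried by the $\varepsilon_j$, and these are structure functions of a geometric crystal in the sense of Berenstein and Kazhdan (\cite{BeK07}).

When $r=r_1$, they can be read off from the weights. This happens for the Rankin--Selberg product of $\GL_m\times\GL_n$, for $\wedge^2$ and $\Sym^2$ of $\GL_n$, for the standard $L$-functions of $\Sp_{2n}$ and $\SO_{2n}$, for the half-spin representation in type $D_5$, and for the $27$-dimensional representation in type $E_6$.

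\begin{thm}[The correction factors]\label{closed}
Suppose that $r=r_1$, and index the variables $b_k$ by the weights $\mu_k$. Fix $j\in J$. The $\alpha_j^\vee$-strings in $\cR$ with more than one element have two or three elements, and their average heights are distinct. List them as $S_1,S_2,\dots$ by increasing average height. Let $b_e^+$, $b_e^-$ and, if $|S_e|=3$, $b_e^0$ be the variables at the top, bottom and middle of $S_e$. Then
$$
\varepsilon_j=\sum_e B_1\cdots B_{e-1}A_e,\qquad
(A_e,B_e)=\begin{cases}
\big(1/b_e^+,\ b_e^-/b_e^+\big)&\text{if }|S_e|=2,\\[2pt]
\big((1+b_e^-/b_e^+)^2/b_e^0,\ (b_e^-/b_e^+)^2\big)&\text{if }|S_e|=3.
\end{cases}
$$
\end{thm}

For example, for $\wedge^2$ of $\GL_n$ there is a variable $b_{ik}=b_{ki}$ for each weight $e_i+e_k$, and
$$
\varepsilon_j=\sum_{k\ne j,j+1}\frac1{b_{jk}}\prod_{\substack{l>k\\ l\neq j,j+1}}\frac{b_{j+1,l}}{b_{jl}} .
$$
For $\Sym^2$ of $\GL_2$ we get a formula without the quadratic characters that occur in \cite{Sak22b}:
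$$
\cH\phi(t_1,t_2)=\int\phi(t_1a^2b,\,t_2bc^2)\,\psi\Big(a+b+c+\frac{t_2}{t_1}\,\frac{(a+c)^2}{a^2b}\Big)\,d^\times a\,d^\times b\,d^\times c .
$$

For Poisson summation it is useful to factor $\cH$ into one-dimensional Fourier convolutions and multiplication operators. We do this in the Rankin--Selberg case. Let $\cF_{[l]}$ be the product of the $\cF_\mu$ over the $\mu\in\cR$ of height $l$. Let $\Psi_l$ be multiplication by $\psi(\sum\alpha_j(t)\inv)$, where the sum is over the pairs $(\mu,j)\in\cR\times J$ with $\hgt\,\mu=l$ and $\mu-\alpha_j^\vee\in\cR$.

\begin{thm}[The Rankin--Selberg case]\label{RS}
Let $G=\GL_{m+n}$ and $M=\GL_m\times\GL_n$. For $\phi\in C_c^\infty(T)$,
$$
\cH\phi=\cF_{[m+n-1]}\,\Psi_{m+n-1}\,\cF_{[m+n-2]}\cdots\cF_{[2]}\,\Psi_2\,\cF_{[1]}\,\phi,
$$
where each factor acts as a unitary operator on $L^2(T,\sigma\inv dt)$.
\end{thm}

The case $n=1$ is \eqref{Jacquet}. We do not treat Archimedean fields, global summation formulas, or representations $r$ outside the Langlands--Shahidi list. When $r$ is reducible, Theorem \ref{main} concerns the product of the $\gamma$-factors of the $r_i$.

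We now describe the proof and its antecedents. The operator $\cH$ is the intertwining integral over $\bar N$, seen after taking a Whittaker integral over $U$ on the right. The Whittaker integral diverges, so we truncate it to large compact subgroups of $U$. This gives Howe vectors and partial Bessel functions, as in \cite{Bar95, CST17}. On any compact piece of $\bar N$ covered by Lusztig's coordinates (\cite{Lus94}), their equivariance produces exactly the integrand of \eqref{H}. The two truncations are then removed by averaging over a small subgroup of $T$, a device from \cite[\S6.3]{SV17} and \cite{BP20}.

Shahidi (\cite{Sha02}) expressed certain local coefficients as Mellin transforms of Bessel functions by means of a related Bruhat decomposition. Over $\mathbb{R}$, Gerasimov, Lebedev and Oblezin (\cite{GLO08}) constructed Baxter operators for $\mathfrak{gl}_n$ and $\mathfrak{so}_{2n+1}$, whose eigenvalues on spherical Whittaker functions are $L$-factors. These are the closest analogues of \eqref{H} known to us. Integrals and sums over geometric crystals compute Whittaker and Bessel functions of principal series in \cite{Rie12, Lam13, CGZ26}. The argument for Theorem \ref{closed} is a birational version of the use of braid moves to derive bracketing rules for crystals, as in \cite{SST18}.

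The paper is arranged as follows. Notation is fixed in \S\ref{groups}, and \S\ref{gamma} recalls Kloosterman integrals and the $\gamma$-factor. The coordinates and a convergence estimate are in \S\ref{coords}, and partial Bessel functions are in \S\ref{partial}. We prove Theorem \ref{main} in \S\ref{proof}, and Theorems \ref{closed} and \ref{RS} in \S\ref{explicit}.

\section{The groups and representations}\label{groups}

Let $\mathfrak{o}$ be the ring of integers of $F$, $\mathfrak{p}$ its maximal ideal and $q=|\mathfrak{o}/\mathfrak{p}|$. We fix an additive character $\psi$ of conductor $\mathfrak{o}$, give $\mathfrak{o}$ volume $1$, and put $d^\times b=db/|b|$. Algebraic groups are identified with their $F$-points.

Let $G$ be split, connected and reductive, with opposite Borel subgroups $TU$ and $T\bar U$ and simple roots $\alpha_i$, $i\in I$. Fix a Chevalley system $x_\beta$. For a simple root we write $x_i$ and $y_i$ for the images of the upper and lower unipotent subgroups of $\mathrm{SL}_2$. Let $\chi_i:U\to F$ and $\bar\chi_i:\bar U\to F$ be the corresponding simple root coordinates; they are homomorphisms. Haar measures on unipotent groups come from the $x_\beta$. Put $K=G(\mathfrak{o})$, let $K_n$ be its $n$-th congruence subgroup, and put $T_n=T\cap K_n$. Finally, set
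$$
s_0=\Big(\sum_{\beta>0}\hgt\,\beta^\vee\Big)\inv .
$$

Let $\dot s_i=x_i(1)y_i(-1)x_i(1)$, and lift any Weyl element by means of a reduced word. If a Weyl element sends $\alpha_i$ to $\alpha_l$, its lift conjugates $x_i(a)$ to $x_l(a)$ and $y_i(a)$ to $y_l(a)$ (\cite[9.3.5]{Spr98}). Matrix multiplication gives
\begin{equation}\label{rank one}
x_i(b)=y_i(b\inv)\,\dot s_i\,\alpha_i^\vee(b)\inv y_i(b\inv),\qquad
y_i(b\inv)=x_i(b)\,\alpha_i^\vee(b)\,\dot s_i\inv x_i(b).
\end{equation}

Let $P=MN$ be the standard parabolic subgroup attached to $J\subset I$, and $\bar P=M\bar N$ its opposite. Put $U_M=U\cap M$, $\bar U_M=\bar U\cap M$, $w=w_0w_J$, and
$$
V=\bar U_MN=\dot w\inv\bar U\dot w,\qquad N'=\dot w\bar N\dot w\inv\subset U .
$$
Let $\delta$, $\delta_M$ and $\delta_P$ be the modulus characters of $TU$, $TU_M$ and $P$, and put $\delta_V=\delta_P\delta_M\inv$. On the open cell $\bar U_MTU_M$ we have $dg=\delta_M(t)\,d\bar u\,dt\,du$. For $j\in J$ we extend $\bar\chi_j$ from $\bar U_M$ to $V$, trivially on $N$. Define characters of $U$ and $V$ by
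$$
\psi(u)=\psi\Big(\sum_{i\in I}\chi_i(u)\Big),\qquad \psi^-(v)=\psi\Big(-\sum_{j\in J}\bar\chi_j(v)\Big).
$$
For $u\in U_M$ we have $\psi(\dot wu\dot w\inv)=\psi(u)=\psi^-(\dot w_Ju\dot w_J\inv)$.

Except in \S\ref{coords}, $J$ omits exactly one simple root $\alpha$. Then $\cR$ is the set of coroots of the roots in $N$, and the weights of $r_i$ are those in which $\alpha^\vee$ has coefficient $i$. Let $\sigma$ be the real power of $\delta_P$ such that $\sigma(\alpha^\vee(b))=|b|$.

We call a representation of $M$ generic if it has a nonzero $(U_M,\psi)$-equivariant functional. We will use the following result of Lapid and Mao.

\begin{prop}[{\cite[Proposition 2.3]{LM15}}]\label{LM}
Let $\pi$ be an irreducible representation of $M$, and let $\xi\in\pi$ and $\tilde\xi\in\tilde\pi$ be fixed by $K_n\cap M$. The integral of $\langle\pi(u)\xi,\tilde\xi\rangle\psi(u)\inv$ over a compact open subgroup of $U_M$ does not depend on the subgroup, provided that it contains one depending only on $n$. The common value is $0$ if $\pi$ is not generic. Otherwise it is $\lambda(\xi)\tilde\lambda(\tilde\xi)$, where $\lambda$ and $\tilde\lambda$ are nonzero Whittaker functionals for $\psi$ and $\psi\inv$, independent of $n$, $\xi$ and $\tilde\xi$.
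\end{prop}

We denote such a stable integral by $\int^{\mathrm{st}}$. For generic $\pi$ we fix $\lambda$ and $\tilde\lambda$ as above, and put
$$
\lambda^-=\lambda\circ\pi(\dot w_J\inv),\qquad W_\xi(g)=\lambda^-(\pi(g)\xi).
$$
By a \emph{Whittaker function} we mean any function $W$ on $M$ that is right invariant under some $K_n\cap M$ and satisfies $W(\bar ug)=\psi^-(\bar u)W(g)$ for $\bar u\in\bar U_M$. The $W_\xi$ are examples.

\section{Kloosterman integrals and the gamma factor}\label{gamma}

For $f\in\sigma^s\cC(M)$ put
$$
W_f(g)=\int_{\bar U_M}f(\bar ug)\psi^-(\bar u)\inv d\bar u,\qquad
\cO_f(t)=\delta_M(t)^{1/2}\int_{U_M}W_f(tu)\psi(u)\inv du .
$$
Both integrals converge absolutely, the second locally uniformly in $t$ (\cite[II.4.2, II.4.5]{Wal03}).

Let $\pi$ be irreducible and generic. By Rodier's theorem (\cite[\S1]{CS80}), the normalized induced representations $\Ind_P^G\pi$ and $\Ind_{\bar P}^G\pi$ each have a one-dimensional space of $(U,\psi)$-equivariant functionals. These spaces are spanned by functionals which, on sections supported in the open $U$-orbit, are given by
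$$
\lambda_P(\ff)=\int_{N'}\lambda(\ff(\dot w\inv n'))\psi(n')\inv dn',\qquad
\lambda_{\bar P}(\ff)=\int_N\lambda(\ff(n))\psi(n)\inv dn .
$$
Let $\cJ\ff(g)=\int_{\bar N}\ff(\bar ng)\,d\bar n$ be the intertwining operator from $\Ind_P^G\pi_s$ to $\Ind_{\bar P}^G\pi_s$. For tempered $\pi$ and $s>0$ it converges absolutely when paired with any vector of the smooth dual (\cite[IV.2.1]{Wal03}). By \cite[Theorem 3.5]{Sha90}, the local coefficient is a product of $\gamma$-factors. Combined with their functional equation, this says that
\begin{equation}\label{Shahidi}
\lambda_{\bar P}\circ\cJ=\gamma(\pi_s)\,\lambda_P .
\end{equation}

Conventions differ in the literature, so we check the normalization of \eqref{Shahidi}. We label the $\gamma$-factors so that, for a principal series induced from $\chi$, they are the products of the Tate factors of the $\chi\circ\mu$ over the weights $\mu$. Another choice of measures and of representatives compatible with $\psi$ changes the local coefficient by a constant and by a fixed value of the central character. It therefore suffices to test principal series. There $\cJ$ factors along the reduced word of $w$. By the second identity in \eqref{rank one}, the $k$-th factor contributes $\int\chi(\mu_k(b))\psi(b)\,d^\times b=\gamma(1,\chi\inv\circ\mu_k,\psi)$, as required.

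\begin{lemma}\label{existence}
If $s>0$, every $f\in\sigma^s\cC(M)$ has an $r$-Fourier transform.
\end{lemma}

\begin{proof}
Consider a family $\Ind_Q^M(\tau\otimes\chi)$, with $\tau$ square-integrable and $\chi$ unramified and unitary. Either no member is generic, or each member has a line of Whittaker functionals, spanned by a Jacquet integral which is holomorphic in $\chi$. In the second case \eqref{Shahidi} applies to the induced representation itself, and $\cJ$ converges for $\chi$ near the unitary characters. So $\gamma(\pi_s)$, with $\pi$ the generic constituent, is a smooth function of $\chi$. It depends only on the isomorphism class of the induced representation. Extend it by zero to the other families. By the description of the Fourier image of $\cC(M)$ in \cite[VII.2.5, VIII.1.1]{Wal03}, such a function is a multiplier of $\cC(M)$. Apply it to $\sigma^{-s}f$ and multiply the result by $\sigma^s$.
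\end{proof}

\section{Lusztig coordinates}\label{coords}

\subsection{A chart on $\bar N$}
Here $J\subset I$ is arbitrary. Write $w=s_{i_d}\cdots s_{i_1}$ as a reduced word, and put $w_k=s_{i_k}\cdots s_{i_1}$, $\beta_k=w_{k-1}\inv\alpha_{i_k}$ and $\mu_k=\beta_k^\vee$. The $\beta_k$ are the roots in $N$. For $b\in(F^\times)^d$ set
$$
u(b)=x_{i_d}(b_d)\cdots x_{i_1}(b_1),\qquad h(b)=\mu_1(b_1)\cdots\mu_d(b_d).
$$

\begin{lemma}\label{chart}
There are unique $v(b)\in V$ and $\bar n(b)\in\bar N$ such that
\begin{equation}\label{Bruhat}
\bar n(b)=v(b)\,h(b)\,\dot w\inv u(b).
\end{equation}
Their coordinates lie in $\mathbb{Z}[b_1^{\pm1},\dots,b_d^{\pm1}]$. The map $b\mapsto\bar n(b)$ is injective, its image has full measure, and $d\bar n=\delta_V(h(b))^{-1/2}d^\times b$. For $a\in T$ we have $a\bar n(b)a\inv=\bar n(b')$, where $b'_k=\alpha_{i_k}(a)b_k$.
\end{lemma}

\begin{proof}
Uniqueness holds because $V\cap\bar N=1$. Put $h_k=\mu_1(b_1)\cdots\mu_k(b_k)$. We claim that
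$$
x_{i_k}(b_k)\cdots x_{i_1}(b_1)=\bar u_k\,\dot w_k\,h_k\inv\,x_{-\beta_k}(z_k)\cdots x_{-\beta_1}(z_1)
$$
for some $\bar u_k\in\bar U$ depending only on $b_1,\dots,b_k$, with
$$
z_k=\pm\beta_k(h_{k-1})\inv\big(b_k\inv+\bar\chi_{i_k}(\bar u_{k-1})\big).
$$
To pass from $k-1$ to $k$, put $i=i_k$ and apply \eqref{rank one} to $x_i(b_k)$. Write $y_i(b_k\inv)\bar u_{k-1}=\bar u'y_i(z)$ with $\bar\chi_i(\bar u')=0$. Since $\dot s_i$ and $T$ normalize $\ker\bar\chi_i$, we can move $\bar u'$ to the left. Moving $y_i(z)$ to the right past $\dot w_{k-1}h_{k-1}\inv$ then proves the claim. The case $k=d$ gives \eqref{Bruhat}, and only the $b_k$ have been inverted.

The map $b\mapsto z$ is triangular, and $z_k$ is an invertible affine function of $b_k\inv$. Hence it is injective with image of full measure. The exponent of $|b_l|$ in $d\bar n/d^\times b$ is $-1-\langle\sum_{k>l}\beta_k,\mu_l\rangle$. If $\rho$ is the half-sum of the positive roots, then $\sum_{k>l}\beta_k=w_l\inv\rho-w\inv\rho$ and $\langle w_l\inv\rho,\mu_l\rangle=-1$. So the exponent is $\langle w\inv\rho,\mu_l\rangle$. Since $-2w\inv\rho$ is the sum of the roots in $V$, the formula for $d\bar n$ follows. The last assertion follows from $au(b)a\inv=u(b')$ and the uniqueness of the decomposition in $\bar U\dot wT\bar N$.
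\end{proof}

By \eqref{Bruhat}, $\dot w\inv u(b)=h(b)\inv v(b)\inv\bar n(b)$ lies in $Uh(b)\inv\bar U$, and $\varepsilon_j(b)=-\bar\chi_j(v(b))$. Therefore the phase in \eqref{H} is
\begin{equation}\label{phase}
\psi\Big(\sum_k b_k+\sum_j\frac{\varepsilon_j(b)}{\alpha_j(t)}\Big)=\psi(u(b))\,\psi^-(tv(b)t\inv).
\end{equation}

\subsection{A convergence estimate}
For a positive character $\nu$ of $T$, define $\langle\nu,\mu\rangle$ by $\nu(\mu(b))=|b|^{\langle\nu,\mu\rangle}$, and put
$$
\Phi_\nu(\bar utk)=\delta(t)^{-1/2}\nu(t)\qquad(\bar u\in\bar U,\ t\in T,\ k\in K).
$$
Estimates like the next one appear in \cite[\S6.3]{SV17} and \cite[Appendix B]{BP20}. The coordinates above give a short proof.

\begin{lemma}\label{convergence}
Suppose that $\langle\nu,\alpha_i^\vee\rangle<s_0$ for all $i$. For every $C>0$, the function $\Phi_\nu$ is integrable over $\{u\in U:|\chi_i(u)|\le C\text{ for all }i\}$.
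\end{lemma}

\begin{proof}
Choose $0<\epsilon<s_0$ larger than all the $\langle\nu,\alpha_i^\vee\rangle$. Any $u\in U$ lies in $\bar U\prod_i\alpha_i^\vee(a_i)K$ with all $|a_i|\ge1$. Hence $\Phi_\nu\le\Phi^{1-\epsilon}$ and $\Phi\le1$ on $U$, where $\Phi$ corresponds to the trivial character.

Apply Lemma \ref{chart} with $J=\emptyset$, so that $u(b)\in\bar U\dot w_0h(b)\inv\bar n(b)$. The invariant integral on $T\bar U\backslash G$ can be computed over either $U$ or $\dot w_0\bar U$. This gives
$$
du=\delta(h(b))\,d\bar n=\delta(h(b))^{1/2}d^\times b .
$$
Also $\Phi(u(b))=\delta(h(b))^{-1/2}\Phi(\dot w_0\bar n(b))\le\delta(h(b))^{-1/2}$, because $\dot w_0\bar U\subset UK$. Thus
$$
\Phi_\nu(u)\,du\le\prod_k|b_k|^{c_k}\,d^\times b,\qquad c_k=\epsilon\,\hgt\,\mu_k>0,\qquad\sum_kc_k<1 .
$$
Since $\chi_i(u(b))=\sum_{i_k=i}b_k$, the resulting integral is a product over $i$. In one factor, consider the region where $\max|b_k|=q^l$. It contributes $O(q^{lc})$, where $0<c<1$ is the sum of the relevant $c_k$. It also contributes $O(q^{l(c-1)})$, because the largest variable is confined to a ball of radius $C$ once the others are fixed. We sum the first bound over $l\le0$ and the second over $l>0$.
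\end{proof}

The lemma also applies to $M$, whose constant is at least $s_0$. We write $\Phi^M_\nu$ for the corresponding function on $M$.

\section{Partial Bessel functions}\label{partial}

From now on $0<s<s_0$ and $\nu=\sigma^s\delta_M^{\eta}$, where $\eta>0$ is so small that
\begin{equation}\label{nu}
\langle\nu,\mu\rangle>0\quad(\mu\in\cR),\qquad\langle\nu,\alpha_i^\vee\rangle<s_0\quad(i\in I).
\end{equation}
For a Whittaker function $W$, put $\|W\|=\sup_M|W|/\Phi_\nu^M$.

\subsection{Howe vectors}
For $m\ge0$, let $U_m$ be the compact open subgroup $\prod_{\beta>0}x_\beta(\mathfrak{p}^{-m\,\hgt\,\beta})$ of $U$. These groups exhaust $U$ and are normalized by $T(\mathfrak{o})$. Since $w$ preserves the heights of the roots of $M$,
\begin{equation}\label{Um}
U_m=(U_m\cap M)(U_m\cap N)=\dot w(U_m\cap M)\dot w\inv\,(U_m\cap N').
\end{equation}
For a function $E$ on $G$ and a Whittaker function $W$ on $M$, put
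$$
E_m(g)=\int_{U_m}E(gu)\psi(u)\inv du,\qquad W_m(g)=\int_{U_m\cap M}W(gu)\psi(u)\inv du .
$$
Then $E_m(gu)=\psi(u)E_m(g)$ for $u\in U_m$, and likewise for $W_m$. Let $\cO_m(W)$ be the restriction of $W_m$ to $T$, multiplied by $\delta_M^{1/2}$.

For $n\ge1$, let $\kappa_n(u)$ be the average of $\psi(aua\inv)\inv$ over $a\in T_n$. The image of $T_n$ under the simple roots is open in $(F^\times)^I$. So $\kappa_n$ is bounded by $1$ and is supported on a set as in Lemma \ref{convergence}.

\begin{lemma}\label{smoothing}
Let $\phi\in C_c^\infty(T)$ be $T_n$-invariant. Let $E$ be a locally constant, right $T_n$-invariant function on $G$ with $|E|\ll\Phi_\nu$. Then
$$
\lim_{m\to\infty}\int_T\phi\,\delta^{1/2}E_m\,dt=\int_T\int_U\phi(t)\delta(t)^{1/2}E(tu)\kappa_n(u)\,du\,dt,
$$
and the right side converges absolutely. The same holds with $M$ in place of $G$.
\end{lemma}

\begin{proof}
For $a\in T_n$ we have $E(tu)=E(ta\inv\cdot aua\inv)$. Changing variables and averaging over $a$, we can replace $\psi(u)\inv$ by $\kappa_n(u)$ in the integral over $T\times U_m$. Now use Lemma \ref{convergence} and dominated convergence.
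\end{proof}

Thus if $\|W\|<\infty$, the functions $\cO_m(W)$ converge to a distribution $\cO(W)$ on $T$.

\subsection{Spectral expansion}
For $f\in\sigma^s\cC(M)$ and $\pi$ irreducible and tempered, let $f^\vee(g)=f(g\inv)$ and put
$$
f_{\pi_s}(g)=\tr\big(\pi_s(g)\pi_s(f^\vee)\big),\qquad
W_{f,\pi_s}(g)=\int_{\bar U_M}^{\mathrm{st}}f_{\pi_s}(\bar ug)\psi^-(\bar u)\inv d\bar u .
$$
By Proposition \ref{LM}, $W_{f,\pi_s}$ vanishes unless $\pi$ is generic, and then it is $W_\xi$ for some $\xi\in\pi_s$. Let $d\pi$ be the Plancherel measure. The next lemma is a form of the Whittaker--Plancherel formula (compare \cite[\S6.3]{SV17} and \cite[\S2.14]{BP21}).

\begin{lemma}\label{Plancherel}
If $\pi$ is tempered and generic, then $\|W_\xi\|<\infty$ for all $\xi\in\pi_s$. For $f\in\sigma^s\cC(M)$ we have
$$
W_f(g)=\int W_{f,\pi_s}(g)\,d\pi .
$$
The $W_{f,\pi_s}$ are right invariant under a common $K_n\cap M$, have uniformly bounded norms, and vanish outside a set of $\pi$ of finite measure. In particular, $\|W_f\|<\infty$ and $\cO(W_f)=\cO_f$.
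\end{lemma}

\begin{proof}
After twisting by $\sigma^{-s}$ we may work with $s=0$ and $\nu=\delta_M^\eta$. In this proof $K$ and $K_n$ stand for their intersections with $M$. Let $f$ be bi-$K_n$-invariant. The Plancherel formula gives $f=\int f_\pi\,d\pi$, and the $\pi$ with $K_n$-fixed vectors have finite total measure (\cite[VIII.1]{Wal03}). By \cite{CHH88} and uniform admissibility, $|f_\pi|\ll\Xi$ uniformly in $\pi$, where $\Xi$ is the Harish-Chandra function. For fixed $g$ the stable integrals stabilize uniformly in $\pi$. This proves the expansion of $W_f$.

It remains to bound the norms. Let $W$ be a right $K_n$-invariant Whittaker function and let $k\in K$. Equivariance under the $y_j(\mathfrak{p}^n)$ shows that $W(tk)=0$ unless $|\alpha_j(t)|\ge q^{-n}$ for all $j$. There is $n'\ge n$ such that $t\inv(K_{n'}\cap TU_M)t\subset K_n$ for all such $t$. By the Iwahori factorization of $K_{n'}$,
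$$
W(k'tk)=W(tk)\qquad(k'\in K_{n'}).
$$
For $W=W_\xi$, averaging over $k'$ turns $W(tk)$ into a fixed matrix coefficient, so $|W(tk)|\ll\Xi(t)$. For $W=W_{f,\pi}$, it turns $W(tk)$ into the stable integral of a bi-$K_{n'}$-invariant sum of matrix coefficients. By Proposition \ref{LM}, this integral can be taken over a compact group independent of $\pi$, $t$ and $k$. So again $|W(tk)|\ll\Xi(t)$, now uniformly in $\pi$. Finally, $\Xi(t)\ll\delta_M(t)^{-1/2+\eta}$ for these $t$, by \cite[II.1.1]{Wal03}.
\end{proof}

\subsection{Bessel functions}
Let $\pi$ be irreducible and generic. Regard $\tilde\lambda$ as a generalized vector of $\pi$. Then $\mathcal{B}_\pi(g)=\lambda^-(\pi(g)\tilde\lambda)$ is a distribution on $M$, equivariant under $\psi^-$ on the left and $\psi$ on the right. On the open cell it is therefore of the form
$$
\mathcal{B}_\pi(\bar utu)=\psi^-(\bar u)\psi(u)\,\delta_M(t)^{-1/2}j_\pi(t)
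$$
for a distribution $j_\pi$ on $T$. This is our normalization of the Bessel function; we do not need to know that it is smooth. By Proposition \ref{LM}, $(W_\xi)_m$ tends to $\lambda(\xi)\mathcal{B}_\pi$ as a distribution on $M$. Restricting to the open cell, we obtain
\begin{equation}\label{Bessel}
\cO(W_\xi)=\lambda(\xi)\,j_\pi .
\end{equation}

\section{Proof of the formula for the Hankel transform}\label{proof}

Let $D_R=\{b:R\inv\le|b_k|\le R\text{ for all }k\}$, and let $\cH_R$ be the operator \eqref{H} with the integral taken over $D_R$. Its transpose preserves $C_c^\infty(T)$, so $\cH_R$ acts on distributions and commutes with weak limits.

\subsection{The geometric calculation}
Let $W$ be a Whittaker function with $\|W\|<\infty$. Define a function $E^W$ on $G$, supported on $P\dot w\inv N'(\mathfrak{o})$, by
$$
E^W(n_1g\dot w\inv n_2)=\delta_P(g)^{1/2}W(g)\qquad(n_1\in N,\ g\in M,\ n_2\in N'(\mathfrak{o})).
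$$
It is $(V,\psi^-)$-equivariant on the left. It is right $T_n$-invariant whenever $W$ is.

\begin{prop}\label{geometric}
The limit $\cH\cO(W)=\lim_R\cH_R\cO(W)$ exists. If $W$ and $\phi\in C_c^\infty(T)$ are right $T_n$-invariant, then
\begin{equation}\label{triple}
\langle\cH\cO(W),\phi\rangle=\int_T\int_{\bar N}\int_U\phi(t)\delta_V(t)^{-1/2}E^W(t\bar nu)\,\kappa_n(u)\,du\,d\bar n\,dt .
\end{equation}
The integral of the absolute value is at most $\|W\|$ times a constant independent of $W$.
\end{prop}

\begin{proof}
Write $E=E^W$. Put $\Phi'_\nu(vtk)=\delta_V(t)^{1/2}\nu(t)$ for $v\in V$, $t\in T$ and $k\in K$. Since $\dot w\inv N'(\mathfrak{o})\subset K$, we have $|E|\le\|W\|\Phi_\nu'$. By the first condition in \eqref{nu} and the Gindikin--Karpelevich formula,
$$
\int_{\bar N}\Phi'_\nu(\bar ng)\,d\bar n=\Phi_\nu(g)\prod_{\mu\in\cR}\frac{1-q^{-1-\langle\nu,\mu\rangle}}{1-q^{-\langle\nu,\mu\rangle}} .
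$$
Together with Lemma \ref{convergence}, this proves the last assertion.

Now consider
$$
\Lambda(R,m)=\int_T\int_{\bar n(D_R)}\phi(t)\delta_V(t)^{-1/2}E_m(t\bar n)\,d\bar n\,dt .
$$
By \eqref{Um} and the definition of $E$,
$$
E_m(t\dot w\inv)=\delta_P(t)^{1/2}W_m(t)=\delta_V(t)^{1/2}\cO_m(W)(t).
$$
Take $m$ so large that $u(D_R)\subset U_m$. For $b\in D_R$, equation \eqref{Bruhat} and the equivariance of $E_m$ on both sides give
$$
E_m(t\bar n(b))=\psi^-(tv(b)t\inv)\,\psi(u(b))\,\delta_V(th(b))^{1/2}\,\cO_m(W)(th(b)).
$$
By \eqref{phase} and the formula for $d\bar n$ in Lemma \ref{chart}, we get $\Lambda(R,m)=\langle\cH_R\cO_m(W),\phi\rangle$. As $m\to\infty$, this tends to $\langle\cH_R\cO(W),\phi\rangle$.

On the other hand, for $a\in T_n$ we have
$$
E(t\bar nu)=E(ta\inv\cdot a\bar na\inv\cdot aua\inv).
$$
Conjugation by $a$ preserves $\bar n(D_R)$, $U_m$ and their measures. So we may replace $\psi(u)\inv$ by $\kappa_n(u)$ in $\Lambda(R,m)$. By dominated convergence, $\langle\cH_R\cO(W),\phi\rangle$ is the right side of \eqref{triple} with $\bar N$ replaced by $\bar n(D_R)$. These sets increase to a set of full measure, and letting $R\to\infty$ finishes the proof.
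\end{proof}

\subsection{The eigenvalue}

\begin{prop}\label{eigenvalue}
If $\pi$ is irreducible, tempered and generic, and $\xi\in\pi_s$, then
$$
\cH\cO(W_\xi)=\gamma(\pi_s)\,\cO(W_\xi).
$$
\end{prop}

\begin{proof}
Let $\ff\in\Ind_P^G\pi_s$ be supported on $P\dot w\inv N'(\mathfrak{o})$, with value $\xi$ on $\dot w\inv N'(\mathfrak{o})$. Then $E^{W_\xi}=\lambda^-\circ\ff$ and $\lambda_P(\ff)=\lambda(\xi)$. We first check that
\begin{equation}\label{swap}
\int_{\bar N}\lambda^-(\ff(\bar ng))\,d\bar n=\lambda^-(\cJ\ff(g)).
\end{equation}
The left side converges absolutely, by the estimate in the previous proof. Choose a compact open subgroup $K'\subset M$ such that $g\inv K'g$ fixes $\ff$. The integrals of $\ff(\bar ng)$ over $K'$-stable compact open subsets of $\bar N$ lie in the finite-dimensional space $\pi_s^{K'}$. They converge there to $\cJ\ff(g)$, and \eqref{swap} follows.

Fix $\phi\in C_c^\infty(T)$. For $\ff'\in\Ind_{\bar P}^G\pi_s$, the set $\ff'(K)$ is finite, so $|\lambda^-\circ\ff'|\ll\Phi_\nu$ by Lemma \ref{Plancherel}. By Lemma \ref{smoothing}, we can define
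$$
\ell(\ff')=\lim_{m\to\infty}\int_T\phi\,\delta^{1/2}\,(\lambda^-\circ\ff')_m\,dt .
$$
The $U_m$ exhaust $U$, so $\ell$ is $(U,\psi)$-equivariant. Hence it is a multiple of $\lambda_{\bar P}$. If $\ff'$ is supported in $\bar PN$, then \eqref{Um} and \eqref{Bessel} give
$$
\ell(\ff')=\int_N\langle\cO(W_{\ff'(n)}),\phi\rangle\,\psi(n)\inv dn=\langle j_{\pi_s},\phi\rangle\,\lambda_{\bar P}(\ff').
$$
Therefore $\ell=\langle j_{\pi_s},\phi\rangle\lambda_{\bar P}$.

In \eqref{triple}, replace $\bar n$ by $t\inv\bar nt$. This introduces the factor $\delta_P(t)$, and $\delta_P\delta_V^{-1/2}=\delta^{1/2}$. By \eqref{swap}, Lemma \ref{smoothing} and \eqref{Shahidi},
$$
\langle\cH\cO(W_\xi),\phi\rangle=\ell(\cJ\ff)=\gamma(\pi_s)\,\lambda(\xi)\,\langle j_{\pi_s},\phi\rangle .
$$
In view of \eqref{Bessel}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The existence of $f'$ is Lemma \ref{existence}. The statement about $j_{\pi_s}$ follows from Proposition \ref{eigenvalue} and \eqref{Bessel}. Let $f'$ be any $r$-Fourier transform of $f$. By \eqref{FE}, $W_{f',\pi_s}=\gamma(\pi_s)W_{f,\pi_s}$ for generic $\pi$, and both functions vanish for the other $\pi$. The bounds in Lemma \ref{Plancherel} allow us to apply Fubini's theorem in \eqref{triple} and in Lemma \ref{smoothing}. Hence
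\begin{equation}\label{spectral}
\langle\cH\cO_f,\phi\rangle=\int\langle\cH\cO(W_{f,\pi_s}),\phi\rangle\,d\pi
=\int\gamma(\pi_s)\langle\cO(W_{f,\pi_s}),\phi\rangle\,d\pi=\langle\cO_{f'},\phi\rangle
\end{equation}
for every $\phi\in C_c^\infty(T)$.
\end{proof}

\subsection{The fundamental lemma}
The basic functions $\mathbb{L}$ and $\mathbb{L}'$ are the bi-$M(\mathfrak{o})$-invariant functions such that, for unramified tempered $\pi$,
$$
\tr\,\pi_s(\mathbb{L}^\vee)=\prod_iL(1-is,\tilde\pi,r_i),\qquad
\tr\,\pi_s(\mathbb{L}'^{\vee})=\prod_iL(is,\pi,r_i).
$$
Since $0<is<1$ whenever $r_i\ne0$, both products are smooth in $\pi$. So $\mathbb{L},\mathbb{L}'\in\sigma^s\cC(M)$.

\begin{cor}\label{FL}
For every $f$ in the spherical Hecke algebra of $M$, we have $\cH\cO_{f*\mathbb{L}}=\cO_{f*\mathbb{L}'}$.
\end{cor}

\begin{proof}
For unramified generic $\pi$, the ratio of the second product to the first is $\gamma(\pi_s)$. For the other generic $\pi$, both sides of \eqref{FE} vanish. So $f*\mathbb{L}'$ is an $r$-Fourier transform of $f*\mathbb{L}$.
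\end{proof}

\section{The correction factors}\label{explicit}

\subsection{Strings of weights}

\begin{proof}[Proof of Theorem \ref{closed}]
Since $r=r_1$, the sum of two elements of $\cR$ is never a coroot. So no reduced word of $w$ admits a braid move other than a commutation. Consequently $u(b)$ and $\varepsilon_j(b)$ do not depend on the reduced word, once the variables are indexed by $\cR$. A string with four elements is also impossible, since the sum of its middle two would be a coroot.

Put $\zeta=\rho-\alpha_j/2$. Then $\langle\zeta,\mu\rangle$ is the average height of the string through $\mu$. The weight $\zeta$ is dominant, and it vanishes on no coroot other than $\pm\alpha_j^\vee$. Let $\mu\ne\mu'$ be the bottoms of two strings with more than one element. For an invariant inner product we have $(\mu,\mu'+\alpha_j^\vee)\ge0$ and $(\mu,\alpha_j^\vee)<0$. So $(\mu,\mu')>0$, and $\mu-\mu'$ is a coroot other than $\pm\alpha_j^\vee$. Hence the average heights are distinct.

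Move $\zeta$ slightly within the wall of $\alpha_j^\vee$ so that it separates all strings. Then move it by a much smaller amount into the dominant chamber. The ray from the resulting point in the direction $-\omega_\alpha$, where $\omega_\alpha$ is the fundamental weight, crosses exactly the walls of $\cR$, one at a time. It gives a reduced word of $w$ in which each string occupies consecutive positions, from bottom to top, and in which $S_1,S_2,\dots$ appear in this order.

Let $z\in F$ be small. We move $x_j(z)$ from right to left in the product $u(b)x_j(z)$, one string at a time. Suppose that we have passed the first $k$ letters, that $w_k\alpha_j=\alpha_a$ is simple, and that the moving factor is $x_a(y)$. Let $S$ be the next string and put $l=i_{k+1}$. Then $w_kS$ is the $\alpha_a^\vee$-string through $\alpha_l^\vee$. Together with $\alpha_a^\vee$, it exhausts the positive coroots of the subsystem spanned by $\alpha_a^\vee$ and $\alpha_l^\vee$, because no coroot contains $\alpha^\vee$ twice. So this subsystem has type $A_1\times A_1$, $A_2$ or $B_2$, and the letters belonging to $S$ are $(l)$, $(l,a)$ or $(l,a,l)$, respectively.

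If $|S|=1$, the two factors commute and nothing changes. If $S=S_e$, we drop the index $e$ and use the rank two relations (\cite[Proposition 7.1]{BZ01}), which can be checked in $\mathrm{SL}_3$ and $\Sp_4$:
\begin{align*}
x_a(b^+)x_l(b^-)x_a(y)&=x_l\Big(\frac{b^-y}{b^++y}\Big)\,x_a(b^++y)\,x_l\Big(\frac{b^+b^-}{b^++y}\Big),\\
x_l(b^+)x_a(b^0)x_l(b^-)x_a(y)&=x_a\Big(\frac{b^0(b^-)^2y}{Y}\Big)\,x_l\Big(\frac YX\Big)\,x_a\Big(\frac{X^2}Y\Big)\,x_l\Big(\frac{b^+b^0b^-}X\Big).
\end{align*}
Here $X=b^+b^0+(b^++b^-)y$ and $Y=(b^+)^2b^0+(b^++b^-)^2y$. In both cases the new moving factor belongs to the simple root $w_{k+|S|}\alpha_j$, and its parameter is $B_ey/(1+A_ey)$. The product of the variables of $S$ is unchanged, while $b^+$ (respectively $(b^+)^2b^0$) is multiplied by $1+A_ey$. So $h(b)$ is multiplied by $\alpha_j^\vee(1+A_ey)$.

These factors telescope. With $\alpha_{j'}=w\alpha_j$, we arrive at
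\begin{equation}\label{moved}
u(b)x_j(z)=x_{j'}(z')u(b'),\qquad
h(b')=h(b)\,\alpha_j^\vee\Big(1+z\sum_eB_1\cdots B_{e-1}A_e\Big).
\end{equation}
Multiply the first equality on the left by $\dot w\inv$, and compare the $T$-components in $UT\bar U$. On the right we get $h(b')\inv$. On the left, use
$$
\dot w\inv u(b)\in Uh(b)\inv y_j(\varepsilon_j)\ker\bar\chi_j,\qquad
y_j(\varepsilon_j)x_j(z)\in x_j(F)\,\alpha_j^\vee(1+z\varepsilon_j)\inv y_j(F).
$$
Since $x_j(z)$ normalizes $\ker\bar\chi_j\subset\bar U$, we get $h(b)\inv\alpha_j^\vee(1+z\varepsilon_j)\inv$. The cocharacter $\alpha_j^\vee$ is injective near $1$, so \eqref{moved} gives the formula for $\varepsilon_j$.
\end{proof}

\subsection{The Rankin--Selberg case}
For $t\in T$, put $\iota(t)=\dot w_Jt\inv\dot w_J\inv$. The element $\dot w_J^2$ is central in $M$. We write $\omega_\pi$ for the central character of $\pi$.

\begin{lemma}\label{symmetric}
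For $\phi,\phi'\in C_c^\infty(T)$,
$$
\langle\cH\phi,\phi'\rangle=\int_{\pi\ \mathrm{generic}}\gamma(\pi_s)\,\omega_\pi(\dot w_J^2)\,\langle j_{\pi_s},\phi\circ\iota\rangle\,\langle j_{\pi_s},\phi'\rangle\,d\pi .
$$
\end{lemma}

\begin{proof}
Choose $f\in C_c^\infty(\bar U_MTU_M)$ with $\cO_f=\phi$. By Proposition \ref{LM}, $W_{f,\pi_s}=W_\xi$ with $\xi=\pi_s(f^\vee)\pi_s(\dot w_J)\tilde\lambda$. Writing $g=\bar utu$ and using the equivariance of $\mathcal{B}_{\pi_s}$, we find
$$
\lambda(\xi)=\int_Mf(g)\,\mathcal{B}_{\pi_s}(\dot w_Jg\inv\dot w_J)\,dg=\omega_\pi(\dot w_J^2)\,\langle j_{\pi_s},\phi\circ\iota\rangle .
$$
Now apply \eqref{Bessel} and \eqref{spectral}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{RS}]
The weights are $\mu_{ik}=e_i-e_{m+k}$, of height $m+k-i$, for $i\le m$ and $k\le n$. Write a point of $T$ as $(x,y)$ and its product with $h(b)$ as $(x',y')$, so that
$$
x_i'=x_i\prod_kb_{ik},\qquad y_k=y_k'\prod_ib_{ik}.
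$$
By Theorem \ref{closed}, the argument of $\psi$ in \eqref{H} is
\begin{equation}\label{RS phase}
\Omega=\sum_{i,k}b_{ik}
+\sum_{i<m}\sum_k\frac{x_{i+1}\prod_{l<k}b_{i+1,l}}{x_i\prod_{l\le k}b_{il}}
+\sum_{k<n}\sum_i\frac{y'_{k+1}\prod_{l<i}b_{l,k+1}}{y'_k\prod_{l\le i}b_{lk}} .
\end{equation}

We may take $\phi=\phi_1\otimes\phi_2$ and test against $\phi'=\phi_1'\otimes\phi_2'$. The Bessel function of a representation of $\GL_m\times\GL_n$ is a tensor product. By Lemma \ref{symmetric}, $\langle\cH\phi,\phi'\rangle$ is therefore unchanged when $(\phi_2,\phi_2')$ is replaced by $(\phi_2'\circ\iota,\phi_2\circ\iota)$, where $\iota(y)_k=y_{n+1-k}\inv$. Hence
$$
\langle\cH\phi,\phi'\rangle=\lim_{R\to\infty}\int_{D_R}\int_T\phi'(x,\iota y')\,\phi(x',\iota y)\,\psi(\Omega)\,dx\,dy'\,d^\times b .
$$

Take $t=(x,\iota y')$ as the new variable, and attach $b_{ik}$ to the weight $\mu'_{ik}=\mu_{i,n+1-k}$, which has height $m+n+1-i-k$. Put $t_c=t\prod_{i+k\le c}\mu'_{ik}(b_{ik})$. Then $(x',\iota y)=t_{m+n}$. The terms indexed by $(i,k)$ in the last two sums of \eqref{RS phase} are
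$$
\alpha_i(t_{i+k})\inv\quad(i<m),\qquad\alpha_{m+n-k}(t_{i+k})\inv\quad(k<n).
$$
These are exactly the roots $\alpha_j$ with $\mu'_{ik}-\alpha_j^\vee\in\cR$. So the integral over $D_R$ is the composition in the theorem, applied to $\phi$ and paired with $\phi'$, with each $\cF_\mu$ truncated to $R\inv\le|b|\le R$.

The Mellin transform diagonalizes the truncated $\cF_\mu$ on $L^2(T,\sigma\inv dt)$. Its multiplier at $\chi\sigma^{1/2}$, for unitary $\chi$, is
$$
\int_{R\inv\le|b|\le R}\chi(\mu(b))\,|b|^{1/2}\psi(b)\,d^\times b .
$$
If $\chi\circ\mu$ is ramified, at most one value of $|b|$ contributes, and it gives a normalized Gauss sum. Otherwise only $|b|\le q$ contributes. So the multiplier is bounded uniformly in $R$ and $\chi$. It converges to $\gamma(\frac12,\chi\inv\circ\mu,\psi)$, which has absolute value $1$. Thus the truncated operators are uniformly bounded and converge strongly to unitary operators. The same then holds for their composition, and the theorem follows.
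\end{proof}

\end{document}
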